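\documentclass{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\divergence}{div}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{scal}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\phi{\varphi}
\def\epsilon{\varepsilon}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Deforming three-manifolds to negative curvature]
{Deforming three-manifolds from quasi-negative to negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A nonpositively curved metric on a closed three-manifold that is
negatively curved at one point can be perturbed to have negative
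sectional curvature, unless the fundamental group contains $\Z^2$.
The same holds for nonpositively curved metrics that are real analytic
or have no flat points. The space of nonpositively curved metrics is
locally contractible at each metric that we perturb.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $(M,g)$ be a closed three-manifold of nonpositive sectional
curvature. The metric is called quasi-negatively curved if all
sectional curvatures are negative at some point. The deformation
problem asks whether an arbitrarily small change of such a metric makes
the curvature negative everywhere. By Preissman's theorem, this is
impossible if $\pi_1(M)$ contains $\Z^2$, as it does in an example of
Ernst Heintze, see \cite{BBE}. We prove that there is no other
obstruction. The central step is Theorem \ref{convex thm}. If no
variation of $g$ lowers all vanishing sectional curvatures, then some
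measure obstructs this, and a maximum principle shows that the
complement of its support has convex components.

We obtain the following result.

\begin{theorem}\label{main thm}
Let $(M,g)$ be a smooth closed connected three-manifold of nonpositive
sectional curvature such that $\pi_1(M)$ does not contain $\Z^2$.
Assume that one of the following conditions holds.
\begin{enumerate}
\item\label{case point} All sectional curvatures are negative at some
point.
\item\label{case analytic} The metric is real analytic.
\item\label{case nonflat} The curvature tensor vanishes at no point.
\end{enumerate}
Then there is a smooth symmetric tensor $h$ such that $g+th$ has
negative sectional curvature for all sufficiently small $t>0$.
\end{theorem}

In case \eqref{case point}, the set of planes of curvature zero is
otherwise arbitrary. For example, $g$ may be flat on a large open set.
We do not know whether the theorem remains true when all three
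conditions fail.

Let $\mathcal R^{<0}\subset\mathcal R^{\mathrm{qn}}\subset
\mathcal R^{\le0}$ be the spaces of negatively, quasi-negatively, and
nonpositively curved metrics on $M$, with the smooth topology. Thomas
Farrell and Pedro Ontaneda asked whether $\mathcal R^{\le0}$ is locally
contractible, or at least locally connected \cite{FarrellOntaneda}.
We get a partial answer in dimension three.

\begin{corollary}\label{main cor}
The space $\mathcal R^{\le0}$ is locally contractible at every metric
as in Theorem \ref{main thm}. If $\pi_1(M)$ does not contain $\Z^2$,
the inclusion $\mathcal R^{<0}\subset\mathcal R^{\mathrm{qn}}$ is a
homotopy equivalence.
\end{corollary}

On surfaces, a conformal change solves the deformation problem. Thierry
Aubin and Paul Ehrlich solved its analogue for the Ricci curvature by
local deformations \cite{Aubin,Ehrlich}. Heintze's example shows that
no local method can work for the sectional curvature. For
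three-manifolds of nonnegative curvature, the problem was solved by
Richard Hamilton with the Ricci flow \cite{Hamilton}. That flow does
not preserve nonpositive curvature, and the cross curvature flow of
Bennett Chow and Richard Hamilton \cite{ChowHamilton} degenerates
wherever a sectional curvature vanishes. Variations of the curvature on
planes of curvature zero, and the obstruction given by flat tori, were
studied by Jean-Pierre Bourguignon, Annie Deschamps, Pierrette
Sentenac, and Martin Strake \cite{BDS,Strake}.

Geometrization implies that a manifold as in Theorem \ref{main thm}
carries a hyperbolic metric, see the paper of Jianguo Cao and Xiaoyang
Chen \cite{CaoChen}. This gives no negatively curved metric near $g$,
and we do not use it. The results closest to our argument are rigidity
theorems of Mohammad Ghomi and Joel Spruck \cite{GhomiSpruck} and of
Mohammad Ghomi, Joseph Hoisington, Matteo Raffaelli, and John
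Stavroulakis \cite{GHRS}. They show that a compact convex body in a
nonpositively curved three-dimensional space is flat if the curvature
vanishes on its tangent planes. We have to study convex sets with this
property that are neither compact nor smooth.

Our use of the Hahn--Banach theorem follows a scheme of Dennis Sullivan
\cite{Sullivan}. We apply the Gau{\ss}--Bonnet theorem to parallel
surfaces of convex sets as Bruce Kleiner did in \cite{Kleiner}. The
maximum principle of Jean-Michel Bony \cite{Bony} was applied to zero
sets of curvature by Simon Brendle and Richard Schoen
\cite{BrendleSchoen}.

Section \ref{nota sec} collects notation and known facts. The three
cases of Theorem \ref{main thm} are proved in Sections \ref{point sec},
\ref{analytic sec}, and \ref{nonflat sec}. Corollary \ref{main cor} is
proved in Section \ref{space sec}.

\section{Notation}\label{nota sec}

Throughout, $(M,g)$ is a closed connected three-manifold of nonpositive
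sectional curvature, and $\Gamma=\pi_1(M)$ does not contain $\Z^2$. We
use the metric to identify vectors with covectors and symmetric tensors
with endomorphisms. The Einstein tensor $P=\Ric-\frac12\scal\cdot g$
satisfies
\begin{equation}\label{P eqn}
P(n,n)=-\sec\left(n^\perp\right)\ge0\quad\text{for }\abs n=1,
\qquad\divergence P=0.
\end{equation}
So the curvature is negative at a point precisely if $\rank P=3$ there.
Let $\pi:TM\to M$ be the projection and
$$N=\{n\in TM:\abs n=1,\ Pn=0\}.$$
This compact set consists of the normals to the planes of curvature
zero. The Hodge star identifies the curvature operator with $-P$. Hence
$R(e_1,e_2)=0$ whenever $e_1$ and $e_2$ are orthogonal to some
$n\in N$.

For a symmetric tensor $h$, a unit vector $n$, and an orthonormal basis
$(e_a)$, we set
\begin{equation}\label{L def}
Lh(n)=\sum_{a,\,b=1}^3\left(\nabla^2_{e_a,e_b}h\right)
(n\times e_a,\,n\times e_b).
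\end{equation}
This depends neither on the basis nor on the local orientation. If
$n=e_3\in N$, then $Lh(n)=h_{22;\,11}+h_{11;\,22}-2h_{12;\,12}$, where
semi-colons denote covariant derivatives. The first variation of
$\langle R(e_1,e_2)e_2,e_1\rangle$ in the direction $h$ equals
$-\frac12Lh(n)+h(R(e_1,e_2)e_2,e_1)$. Therefore
\begin{equation}\label{variation}
\left.\frac d{dt}\right|_{t=0}\sec_{g+th}\left(n^\perp\right)
=-\tfrac12Lh(n)\qquad\text{for }n\in N.
\end{equation}
We call $h$ a \emph{negative variation} if $Lh>0$ on $N$. By
\eqref{variation} and compactness, $g+th$ is then negatively curved for
small $t>0$.

The universal cover is denoted by $\tilde M$. Sergei Buyalo and Viktor
Schroeder proved that the fundamental group of a closed nonpositively
curved three-manifold contains $\Z^2$ if its universal cover contains
an isometric copy of $\R^2$ \cite{Buyalo,Schroeder}. So $\tilde M$
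contains no flat plane. It contains no flat half-plane either, since
suitable translates of one would converge to a flat plane.

We recall some facts about a nonempty closed convex set
$D\subset\tilde M$, see \cite{BridsonHaefliger,CheegerGromoll,Walter}.
The distance $d_D$ to $D$ is convex. Every point $y$ has a unique
nearest point $q\in D$, which depends continuously on $y$. If
$y\notin D$, the initial direction of the segment $[q,y]$ is called an
outer normal of $D$. The set $D$ is the closure of a convex totally
geodesic submanifold, its relative interior, and $\partial D$ has
volume zero. The surfaces $\{d_D=s\}$, $s>0$, are of class $C^{1,1}$,
and their second fundamental form is nonnegative almost everywhere. The
Gau{\ss}--Bonnet theorem holds for closed $C^{1,1}$ surfaces by
approximation.

\section{Metrics With Negative Curvature at a Point}\label{point sec}

\begin{theorem}\label{point thm}
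If $\rank P=3$ at some point, then $g$ has a negative variation.
\end{theorem}

\subsection{An Obstructing Measure}

\begin{lemma}\label{measure lem}
If $g$ has no negative variation, there is a probability measure $\mu$
on $N$ such that
\begin{equation}\label{measure eqn}
\int_NLh\,d\mu=0
\end{equation}
for all symmetric tensors $h$ of class $C^2$.
\end{lemma}
\begin{proof}
The functions $Lh$ with smooth $h$ form a subspace of $C^0(N)$ that
misses the open convex cone of positive functions. By the Hahn--Banach
theorem, there is a nonzero functional that vanishes on the subspace
and is nonnegative on the cone. It is given by a measure, which we
normalize. The identity extends to $C^2$ tensors by approximation.
\end{proof}

Until the end of Section \ref{nonflat sec}, we assume that $g$ has no
negative variation, and we fix such a measure. It lifts to the
orientation cover, so we may assume that $M$ is oriented. We define
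$$Z=\operatorname{supp}\mu,\qquad\Sigma=\pi(Z),\qquad
\Omega=M\setminus\Sigma.$$
The set $\Sigma$ is closed and nonempty, and $\rank P\le2$ on it. The
preimages of $\Sigma$ and $\Omega$ in $\tilde M$ are denoted by the
same letters.

\subsection{Two Test Tensors}

The next lemma is our maximum principle. It restricts how a smooth
surface can touch $\Sigma$.

\begin{lemma}\label{test lem}
Let $f$ be smooth near $p\in\Sigma$ with $\nabla f(p)\neq0$. If
$f|_\Sigma$ has a local maximum at $p$, then we have at $p$
\begin{align}
P\nabla f&=0,\label{first order}\\
\nabla^2f(v,v)&\le0\qquad\text{for all }v\perp\nabla f.
\label{second order}
\end{align}
\end{lemma}
\begin{proof}
Let $r=d(p,\cdot)$. Replacing $f$ by $f-f(p)-r^4$, we may assume that
$f(p)=0$ and that $f\le-r^4$ on $\Sigma$ near $p$. For small
$\delta>0$, set
$$\phi(s)=\max\{s+\delta,\,0\}^4.$$
We write $\phi$, $\phi'$, and so on for the compositions with $f$. Near
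$p$, the set $\Sigma\cap\{f\ge-\delta\}$ lies in
$\left\{r^4\le\delta\right\}$. A fixed cut-off function thus turns each
tensor $h$ below into a $C^2$ tensor on $M$ that is unchanged near this
set and vanishes near the rest of $\Sigma$. If $Lh>0$ at all points of
$Z$ over
$$\Sigma_\delta=\Sigma\cap\left\{r^4\le\delta\right\}\cap
\{f>-\delta\},$$
then $Lh\ge0$ on $Z$, with strict inequality over $p$. This contradicts
\eqref{measure eqn}. On $\Sigma_\delta$, we have
\begin{equation}\label{phi ratios}
0<\phi'\le\tfrac\delta3\,\phi''\qquad\text{and}\qquad
\phi'''\ge\tfrac2\delta\,\phi''.
\end{equation}

Suppose that \eqref{first order} fails. Then $\abs{\nabla f\times n}$
has a positive lower bound for $n\in N$ near $p$. By \eqref{L def},
\begin{equation}\label{conformal}
L(\phi g)(n)=\tr_{n^\perp}\nabla^2\phi
=\phi''\abs{\nabla f\times n}^2+O(\phi').
\end{equation}
Here and below, error terms are uniform in $\delta$. By
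\eqref{phi ratios}, this is positive over $\Sigma_\delta$ for small
$\delta$, a contradiction.

Suppose that \eqref{second order} fails for a unit vector $v$. Choose
an oriented orthonormal basis at $p$ with $e_1=v$ and $e_2$ parallel to
$\nabla f$. Let $z$ be a function with $\nabla z(p)=e_3$ and
$\nabla^2z(p)=0$. We use
$$h=\phi'\,dz\otimes dz+\phi\,g.$$
Set $w=\nabla z\times n$, so that $dz(n\times e_a)=\langle
w,e_a\rangle$. The product rule and \eqref{conformal} give
$$Lh(n)=\phi'''\,df(w)^2
+\phi''\left(\nabla^2f(w,w)+\abs{\nabla f\times n}^2+O(r)\right)
+O(\phi').$$
At $p$, we have $w=-n_2e_1+n_1e_2$. So $df(w)$ vanishes only if
$n_1=0$, and then
$$\nabla^2f(w,w)+\abs{\nabla f\times n}^2
=n_2^2\,\nabla^2f(v,v)+n_3^2\abs{\nabla f}^2>0.$$
By compactness, there are constants $c_1,\,c_2>0$ such that
$$c_1\,df(w)^2+\nabla^2f(w,w)+\abs{\nabla f\times n}^2\ge c_2$$
for all unit vectors $n$ near $p$. Now \eqref{phi ratios} shows that
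$Lh>0$ over $\Sigma_\delta$ for small $\delta$. This is again a
contradiction.
\end{proof}

\subsection{Convexity}

\begin{theorem}\label{convex thm}
Every component $C$ of $\Omega\subset\tilde M$ is convex. It is
invariant under the local flow of $PY$ for every smooth vector field
$Y$. Every outer normal $n$ of $\bar C$ satisfies $Pn=0$.
\end{theorem}
\begin{proof}
Fix $x\in C$, and call $y\in C$ visible if $[x,y]\subset\Omega$. The
visible points form an open neighborhood of $x$. For convexity, it
suffices to show that this set is closed in $C$.

We use polar coordinates $(t,\xi)\in(0,\infty)\times\mathbb S^2$ around
$x$. Suppose that $(b,\xi_1)\in C$ is a limit of visible points, but is
not visible. Choose $0<a<b$ and an open neighborhood $O$ of $\xi_1$
such that $\{t\le a\}$ and $\{b\}\times O$ lie in $\Omega$. Let
$\Sigma'$ be the set of $\xi\in O$ for which $[a,b]\times\{\xi\}$ meets
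$\Sigma$. It is closed in $O$ and has $\xi_1$ as a boundary point. So
some small closed disc in $O$ meets $\Sigma'$ in exactly one point
$\xi_0$, which lies on its boundary. This yields a smooth function $u$
on a compact neighborhood $O_0\subset O$ of $\xi_0$ with
$$du\neq0,\qquad u(\xi_0)=0,\qquad
u<0\text{ on }(\Sigma'\cap O_0)\setminus\{\xi_0\}.$$

We regard $u$ as a function on $Q=[a,b]\times O_0$. Choose a vector
field $V$ on $Q$ with $du(V)=1$ and $dt(V)=0$, and a constant
$\lambda>2\max_Q\abs{\nabla^2u(\partial_t,V)}$. Set
$$f=u+\delta e^{\lambda t},\qquad
v=\partial_t-\delta\lambda e^{\lambda t}V.$$
The maximum of $f$ on $\Sigma\cap Q$ is positive. For small $\delta>0$,
we have $f<0$ on $\Sigma\cap\partial Q$, so the maximum is attained in
the interior of $Q$. Moreover, $df\neq0$ and $df(v)=0$. As $u$ is
constant on the radial geodesics, $\nabla^2u(\partial_t,\partial_t)=0$.
Hence
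$$\nabla^2f(v,v)=\delta\lambda e^{\lambda t}
\left(\lambda-2\nabla^2u(\partial_t,V)\right)+O\left(\delta^2\right)>0$$
for small $\delta$. This contradicts \eqref{second order}, so $C$ is
convex.

A theorem of Bony \cite{Bony} states that a closed set is invariant
under the local flow of a smooth vector field, provided that the field
is tangent to every sphere that touches the set from outside, at the
points of contact. By \eqref{first order}, this applies to $\Sigma$ and
$PY$. So $\Omega$, $C$, and $\bar C$ are invariant as well.

Finally, let $q\in\bar C$ be the point nearest to $y\notin\bar C$, with
outer normal $n$. By invariance, a curve in $\bar C$ passes through $q$
with velocity $Pn$. Its distance to $y$ is minimal at $q$. Thus
$P(n,n)=0$, and $Pn=0$ follows from $P\ge0$.
\end{proof}

\subsection{The Stabilizer of a Component}

Fix a component $C$ and let $G\subset\Gamma$ be its stabilizer. The
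quotient $C/G$ is an open subset of $M$, so it has finite volume. As
$C$ is open, convex, and different from $\tilde M$, we have
$\bar C\neq\tilde M$. Fix $o\in C$, and let $H\subset\bar C$ be the
closed convex hull of the orbit $Go$.

\begin{lemma}\label{hull lem}
The quotient $H/G$ is compact.
\end{lemma}
\begin{proof}
Otherwise, there are $x_k\in H$ with $d(x_k,o)=d(x_k,Go)\to\infty$. A
subsequence of the segments $[o,x_k]$ converges to a ray $\rho$ in $H$
with
\begin{equation}\label{ray eqn}
d(\rho(t),Go)=t\qquad\text{for all }t\ge0.
\end{equation}
Let $\rho(\tau(y))$ be the point of the ray nearest to $y$. We claim
that there is $b>0$ such that
\begin{equation}\label{thin eqn}
d(y,\rho(\tau(y)))\le b\qquad
\text{for all }y\in\bar C\text{ with }\tau(y)\ge b.
\end{equation}

Suppose that $y_k\in\bar C$ violates this for $b=k$, and set
$p_k=\rho(\tau(y_k))$. After passing to a subsequence, there are
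$\gamma_k\in\Gamma$ such that $\gamma_kp_k\to p$ and such that the sets
$C_k=\gamma_k\bar C$ converge, in the pointed Hausdorff sense, to a
closed convex set $C_\infty$. The segments $[p_k,y_k]$ are orthogonal
to $\rho$. So $C_\infty$ contains a complete geodesic through $p$ and a
ray from $p$ orthogonal to it.

Let $r_0>0$ be smaller than the injectivity radius of $M$. By
\eqref{ray eqn}, the balls $B_{r_0}(p_k)$ leave every compact subset of
$\tilde M/G$. As $C/G$ has finite volume, we get
$\vol(C_k\cap B_{r_0/2}(p))\to0$. This implies that $C_\infty$ has no
interior points. Indeed, it would otherwise contain a ball
$B_{3s}(y)\subset B_{r_0/2}(p)$. For large $k$, some point of $B_s(y)$
lies outside $C_k$. Moving it away from $C_k$ along the outer normal
geodesic gives a point of $B_{2s}(y)$ at distance at least $s$ from
$C_k$, which contradicts the convergence.

Thus the relative interior of $C_\infty$ is a totally geodesic surface.
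Let $n$ be a unit normal to it at a point $q$. The points of $C_k$
nearest to $\exp_q(n)$ converge to $q$, and the corresponding outer
normals converge to $n$. Theorem \ref{convex thm} gives $Pn=0$. So
$C_\infty$ is flat and hence isometric to a closed convex subset of
$\R^2$. It contains a line and an orthogonal ray, and therefore a
half-plane. This is impossible, and \eqref{thin eqn} follows.

Now consider the closed set
$$H'=\left\{y\in\bar C:\tau(y)\le b\text{ or }d(o,y)\le2b\right\}.$$
Take a segment with endpoints in $H'$ and a maximal subinterval on
which $\tau>b$. By \eqref{thin eqn} and the definition of $H'$, both
ends of the subinterval lie in the convex ball $\bar B_{2b}(o)$. So the
whole subinterval does, and $H'$ is convex. By \eqref{ray eqn} and
\eqref{thin eqn}, we have $\tau\le b$ on $Go$. Hence $H\subset H'$. But
$\rho(3b)$ lies in $H$ and not in $H'$.
\end{proof}

\begin{lemma}\label{cyclic lem}
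The group $G$ is trivial or infinite cyclic.
\end{lemma}
\begin{proof}
All volumes and integrals in this proof are taken in $\tilde M/G$. For
$r>0$, let $D=\bar C\cap\{d_H\le r\}$. This set is convex and
$G$-invariant. By Lemma \ref{hull lem}, $X_s=\{d_D\le s\}/G$ is a
compact oriented three-manifold for $s>0$. Its boundary is nonempty, as
$\bar C\neq\tilde M$. It is aspherical with fundamental group $G$, so
its Euler characteristic $\chi$ depends neither on $r$ nor on $s$. The
Gau{\ss} equation, the Gau{\ss}--Bonnet theorem, and \eqref{P eqn} give
$$-4\pi\chi=-2\pi\chi(\partial X_s)
\le\int_{\partial X_s}P(\nabla d_D,\nabla d_D).$$

Let $0<d_D(y)<\epsilon<1$, and let $q\in D$ be nearest to $y$. If
$d_H(q)<r$, the geodesic $\gamma$ from $q$ to $y$ starts in the
direction of an outer normal of $\bar C$. The nonnegative function
$P(\dot\gamma,\dot\gamma)$ then vanishes at $q$. So
$P(\nabla d_D,\nabla d_D)\le c\epsilon^2$ at $y$, where $c$ depends
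only on $g$. If $d_H(q)=r$, then $\abs{d_H(y)-r}<\epsilon$. We
integrate over $s\in(0,\epsilon)$ and obtain from the coarea formula
$$-4\pi\chi\,\epsilon\le c\epsilon^2\vol\{d_H\le r+1\}
+c\vol\left\{d_{\bar C}<\epsilon,\ \abs{d_H-r}<\epsilon\right\}.$$
Next, we integrate over $r\in[b,b+1]$, divide by $\epsilon$, and let
$\epsilon\downarrow0$. This yields
$$-4\pi\chi\le2c\vol\left(\bar C\cap\{b-1\le d_H\le b+2\}\right).$$
The right-hand side tends to zero as $b\to\infty$. Thus $\chi\ge0$, and
some component of $\partial X_s$ is a sphere or a torus.

The interior of $X_s$ is covered by an open convex set, which is
diffeomorphic to $\R^3$. So $X_s$ is irreducible. If a boundary
component is a sphere, then $X_s$ is a ball. A boundary torus cannot be
$\pi_1$-injective, as $\Gamma$ does not contain $\Z^2$. In that case,
the loop theorem and irreducibility show that $X_s$ is a solid torus,
see \cite{Hempel}.
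\end{proof}

\subsection{The Curvature of a Component}

\begin{proposition}\label{rank prop}
We have $\rank P\le1$ on $\Omega$.
\end{proposition}
\begin{proof}
Every nontrivial element of $\Gamma$ has an axis. So Lemma
\ref{cyclic lem} gives a $G$-invariant complete geodesic $\ell$. The
function $u=\sqrt{1+d_\ell^2}$ is smooth, convex, and $G$-invariant,
and $\abs{\nabla u}\le1$. Away from $\ell$, we have
$$\nabla^2u=u^{-3}\,\nabla d_\ell\otimes\nabla d_\ell
+u^{-1}d_\ell\,\nabla^2d_\ell.$$
Rotating the initial direction of a normal geodesic around $\ell$ gives
a Jacobi field $J$ with $J(0)=0$. As the curvature is nonpositive,
$\nabla^2d_\ell(J,J)=\langle J',J\rangle>0$ away from $\ell$. Hence
$\rank\nabla^2u\ge2$ there.

Let $\eta$ be smooth with compact support in $\tilde M/G$. By Theorem
\ref{convex thm}, the flow of $\eta P\nabla u$ maps $C/G$ onto itself.
So the divergence of this field integrates to zero over $C/G$. Using
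$\divergence P=0$, we get
$$\int_{C/G}\eta\left\langle P,\nabla^2u\right\rangle
=-\int_{C/G}P(\nabla\eta,\nabla u)
\le\max\abs P\cdot\max\abs{\nabla\eta}\cdot\vol(M).$$
Let $\eta\ge0$ increase to $1$ while $\max\abs{\nabla\eta}\to0$. We
obtain $\left\langle P,\nabla^2u\right\rangle=0$ on $C$. Both tensors
are nonnegative, so $\rank P\le1$ on $C\setminus\ell$, and on $C$ by
continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{point thm}]
If $g$ has no negative variation, then $\rank P\le2$ on $\Sigma$ and
$\rank P\le1$ on $\Omega$. So $P$ has rank three nowhere.
\end{proof}

\section{Real Analytic Metrics}\label{analytic sec}

\begin{theorem}\label{analytic thm}
If $g$ is real analytic, then $g$ has a negative variation.
\end{theorem}

We keep the measure $\mu$. As $\rank P\le2$ everywhere, the set
$U=\{\rank P=2\}$ is open. Proposition \ref{rank prop} shows that
$U\subset\Sigma$.

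\begin{lemma}\label{plane lem}
Let $\nu$ be a smooth unit vector field on an open set
$W\subset\Sigma$ such that every element of $Z$ over $W$ equals
$\pm\nu$. Define $Bv=\nabla_v\nu$ for $v\perp\nu$. At all points of $W$
with $P\neq0$, the endomorphism $B$ of $\nu^\perp$ is symmetric and
vanishes on $\im P$.
\end{lemma}
\begin{proof}
Let $e_1,\,e_2$ be an orthonormal basis of $\nu^\perp$ and
$B_{ab}=\langle Be_a,e_b\rangle$. For a function $\eta$ with compact
support in $W$, the product rule gives
$$L(\eta\,\nu\otimes\nu)(\pm\nu)
=2\eta\left(B_{12}^2-B_{12}B_{21}+B_{21}^2-B_{11}B_{22}\right).$$
The support of $\pi_*\mu$ contains $W$. So \eqref{measure eqn} implies
that
\begin{equation}\label{B eqn}
B_{11}B_{22}=B_{12}^2-B_{12}B_{21}+B_{21}^2\qquad\text{on }W.
\end{equation}
We have $P\nu=0$ on $W$. At a point with $P\neq0$, choose $e_1,\,e_2$
as eigenvectors of $P$ with eigenvalues $p_1>0$ and $p_2\ge0$. Then
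$$0=\divergence(P\nu)=p_1B_{11}+p_2B_{22}.$$
So the left-hand side of \eqref{B eqn} is nonpositive, whereas the
right-hand side is a positive definite form in $(B_{12},B_{21})$. It
follows that $B_{12}=B_{21}=B_{11}=p_2B_{22}=0$.
\end{proof}

\begin{corollary}\label{leaf cor}
The set $U$ is foliated by flat totally geodesic surfaces tangent to
$\im P$.
\end{corollary}
\begin{proof}
Apply Lemma \ref{plane lem} locally, with $\nu$ spanning $\ker P$. It
gives $B=0$. The leaves are flat by \eqref{P eqn} and the Gau{\ss}
equation.
\end{proof}

For the case $U=\emptyset$, we quote a special case of a theorem of
Luis Florit and Wolfgang Ziller \cite{FloritZiller}. They attribute the
three-dimensional version to earlier work.

\begin{proposition}\label{product prop}
If $\rank P\le1$ on a closed three-manifold, then the universal cover
of each component of $\{P\neq0\}$ is isometric to the product of a
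surface and $\R$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{analytic thm}]
Suppose that there is no negative variation. Then $\tilde M$ contains a
small flat totally geodesic disc. This is clear if $g$ is flat, and
follows from Corollary \ref{leaf cor} or Proposition
\ref{product prop} otherwise. Restrict the exponential map to a tangent
plane of this disc. Near the origin, we obtain a totally geodesic
isometric immersion. By analyticity, it has these properties
everywhere. Its image is a flat plane, a contradiction.
\end{proof}

\section{Metrics Without Flat Points}\label{nonflat sec}

\begin{theorem}\label{nonflat thm}
If $P$ vanishes nowhere, then $g$ has a negative variation.
\end{theorem}

We have to continue the leaves of Corollary \ref{leaf cor} beyond $U$
without using analyticity.

\subsection{Propagation of the Rank}

Let $\mathcal S$ be the set of smooth symmetric tensors $S\ge0$ on $M$
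with $S(n,n)=0$ for all $n\in Z$, and define
$$k(x)=\max_{S\in\mathcal S}\,\rank S(x).$$
We have $k=3$ precisely on $\Omega$. As $P\in\mathcal S$, we have $k=2$
on $U$. In this section, $X$ denotes a vector field of the form $PY$
with a smooth vector field $Y$ on $M$.

\begin{lemma}\label{accel lem}
We have $\nabla_XX\in\im P$ everywhere.
\end{lemma}
\begin{proof}
On $U$, this follows from Corollary \ref{leaf cor}. It is clear where
$P=0$. At any other point, $\im P$ is spanned by a unit vector $e$.
Since $P\ge0$, we have $(\nabla P)(v,n)=0$ there for all $v,\,n\perp e$.
So $\divergence P=0$ gives $(\nabla_eP)(e,n)=0$. Thus
$\langle\nabla_XX,n\rangle=(\nabla_XP)(Y,n)=0$ for $n\perp e$.
\end{proof}

\begin{lemma}\label{propagation lem}
The function $k$ is constant along the integral curves of $X$.
\end{lemma}
\begin{proof}
For a smooth symmetric tensor $S$, define $h$ by
$h(v,v)=S(X\times v,\,X\times v)$. We have
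$X\times(n\times e_a)=X^an-\langle X,n\rangle e_a$. With the summation
convention, \eqref{L def} becomes
$$Lh(n)=n_in_j\nabla_a\nabla_b\left(X^aX^bS^{ij}-X^aX^iS^{bj}
-X^bX^iS^{aj}+X^iX^jS^{ab}\right).$$
For $n\in Z$, we have $\langle X,n\rangle=\langle\nabla_XX,n\rangle=0$
by Lemma \ref{accel lem}. We expand and omit the terms that contain one
of these factors. With $(An)_b=n_i\nabla_bX^i$, this gives on $Z$
\begin{equation}\label{expansion}
\begin{split}
Lh(n)={}&\left(\nabla^2_{X,X}S\right)(n,n)-2(\nabla_XS)(An,n)
+2S(An,An)\\
&+(\nabla_VS)(n,n)+2S(En,n),
\end{split}
\end{equation}
where the vector field $V$ and the endomorphism field $E$ are smooth on
$M$ and do not depend on $S$.

We regard $S$ as the function $n\mapsto S(n,n)$ on $TM$. For any $V$
and $E$, the last line of \eqref{expansion} is the derivative of this
function along a vector field $D_{V,E}$ on $TM$. The flow of $D_{V,E}$
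covers that of $V$ and is linear on the fibers. Up to a term of the
form $D_{V',E'}S$, we have
$$D_{V,E}^2S=\left(\nabla^2_{V,V}S\right)(n,n)+4(\nabla_VS)(En,n)
+2S(En,En).$$
Set $D_1=D_{X,-A/2}$ and $D_2=D_{0,\sqrt3A/2}$. For a suitable third
field $D_0$ of this type, the right-hand side of \eqref{expansion}
equals $\mathcal GS$, where $\mathcal G=D_1^2+D_2^2+D_0$. So
\eqref{measure eqn} yields
\begin{equation}\label{stationary}
\int\mathcal GS\,d\mu=0\qquad\text{for all smooth symmetric tensors }S.
\end{equation}

Let $\Phi_t$ be the stochastic flow on $TM$ of the Stratonovich
equation
$$d\zeta=\sqrt2\,D_1\circ d\beta^1+\sqrt2\,D_2\circ d\beta^2+D_0\,dt,$$
where $\beta^1,\,\beta^2$ are independent Brownian motions. It is
linear on the fibers, and $M$ is compact. Hence
$S_t=\mathbb E[S\circ\Phi_t]$ is a smooth symmetric tensor, and it
solves Kolmogorov's equation $\partial_tS_t=\mathcal GS_t$, see
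\cite[Chapter V]{IkedaWatanabe}. By \eqref{stationary},
$\int S_t\,d\mu$ is independent of $t$.

Now let $S\in\mathcal S$. Then $S_t$ is nonnegative and has integral
zero, so it vanishes on $Z$. For $n\in Z$, the function $S$ therefore
vanishes on the support of the law of $\Phi_t(n)$. The support theorem
of Daniel Stroock and Srinivasa Varadhan
\cite[Chapter VI]{IkedaWatanabe} states that the support of such a
diffusion contains the solutions obtained by replacing the Brownian
motions with smooth functions. We apply it to the induced equation on
the compact bundle of directions. It follows that $S$ vanishes at the
image of $n$ under the time-one flow of $sD_1+tD_0$, for all $s\in\R$
and $t>0$. Letting $t\downarrow0$, we get $S\circ\Psi_s\in\mathcal S$,
where $\Psi_s$ is the flow of $D_1$. As $\Psi_s$ is a bundle
automorphism that covers the flow of $X$, and $s$ may have either sign,
the claim follows.
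\end{proof}

\subsection{Flat Leaves}

From now on, $P$ vanishes nowhere.

\begin{lemma}\label{foliation lem}
There is an open set $W_0\supset U$ that is foliated by flat totally
geodesic surfaces, each of which is invariant under the flows of all
fields $X$. For $p\notin W_0$, the complete geodesic $\ell_p$ through
$p$ in the direction of $\im P$ is a union of nonconstant integral
curves of such fields, and it does not meet $W_0$.
\end{lemma}
\begin{proof}
Let $W$ be the interior of $\{k=2\}$. It contains $U$, lies in
$\Sigma$, and is invariant by Lemma \ref{propagation lem}. Near each
point of $W$, some $S\in\mathcal S$ has constant rank two. So Lemma
\ref{plane lem} applies, with $\nu$ spanning $\ker S$. Thus
$\nu^\perp$ is integrable on $W$, every $X$ is tangent to the leaves,
and $BX=0$. As $R(e_1,e_2)=0$ on the leaves, the Codazzi equation gives
$$(\nabla_XB)v=(\nabla_vB)X=-B\nabla_vX,$$
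where $\nabla$ is the connection of the leaf. This is a linear
differential equation for $B$ along the integral curves of $X$. So the
interior $W_0$ of $\{x\in W:B=0\}$ is invariant, and the first claim
follows.

The complement of $W_0$ is closed and invariant, and $\rank P=1$ on it.
By Lemma \ref{accel lem}, its nonconstant integral curves are
reparametrized geodesics. Hence the set of points of $\ell_p$ that lie
outside $W_0$ and at which $\ell_p$ is tangent to $\im P$ is open and
closed in $\ell_p$. This proves the second claim.
\end{proof}

We lift this foliation to $\tilde M$.

\begin{lemma}\label{strip lem}
Every leaf $F\subset\tilde M$ is a flat strip bounded by two geodesics
of the form $\ell_p$.
\end{lemma}
\begin{proof}
We show first that $F$ is convex. Any two points of $F$ are joined by a
geodesic polygon in $F$. So it suffices to consider segments $[x,y_0]$
and $[y_0,y_1]=\{y_s:0\le s\le1\}$ in $F$, not on one geodesic, and to
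prove that $[x,y_s]\subset F$ for all $s$. This condition is open in
$s$, because $F$ is totally geodesic.

Suppose that it holds for $s<s_0$. The segments with $s\le s_0$ then
fill a flat totally geodesic triangle. If the side $[x,y_{s_0}]$ lies
in $W_0$, it is tangent to the foliation and lies in $F$. Otherwise, it
has an interior point $p\notin W_0$. The tangent plane of the triangle
at $p$ has curvature zero, so it contains $\im P$. Hence $\ell_p$
passes through $x$ or enters the interior of the triangle. Both
contradict Lemma \ref{foliation lem}.

Thus $F$ is convex and isometric to a convex open subset of $\R^2$. Let
$p\in\bar F\setminus F$. Then $p\notin W_0$, since the leaf through $p$
would otherwise be tangent to $\bar F$ and would meet $F$. The set
$\bar F$ is invariant under the flows of all fields $X$, so it contains
$\ell_p$. Hence the boundary of $F$ consists of complete lines. As $F$
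is neither a plane nor a half-plane, it is a strip.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonflat thm}]
Suppose that there is no negative variation. If $U=\emptyset$, then
$\tilde M$ is the product of a surface and $\R$ by Proposition
\ref{product prop}. It then contains a flat plane, which is impossible.
So some leaf $F$ meets $U$. Choose Euclidean coordinates $(t,s)$ on the
strip $\bar F$ such that $\partial_t$ is parallel to its boundary.

Locally, the leaves are the level sets of a function $z$. The normal
speed $\psi=1/\abs{\nabla z}$ of this family is determined on $F$ up to
a constant factor. As $F$ is simply connected, we obtain a positive
function $\psi$ on all of $F$. All leaves are totally geodesic, so the
variation formula for the second fundamental form gives
\begin{equation}\label{Jacobi}
\nabla^2\psi(v,v)=-\sec(v\wedge\nu)\,\psi\ge0
\end{equation}
for unit vectors $v$ tangent to $F$. For $v=\partial_s$, this is a
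linear ordinary differential equation, which extends $\psi$ smoothly to
$\bar F$.

On a boundary line, $\partial_t$ spans $\im P$, and hence
$\sec(\partial_t\wedge\nu)=-P(\partial_s,\partial_s)=0$. So $\psi$ is
affine and nonnegative on that line, and thus constant. A continuous
convex function on a closed strip that is constant on a line is
constant on all parallel lines. Therefore $\partial_t\psi=0$ on $F$,
and \eqref{Jacobi} gives $P(\partial_s,\partial_s)=0$. As $P\nu=0$ as
well, we have $\rank P\le1$ on $F$. This contradicts
$F\cap U\neq\emptyset$.
\end{proof}

Theorems \ref{point thm}, \ref{analytic thm}, and \ref{nonflat thm}
together prove Theorem \ref{main thm}.

\section{Spaces of Metrics}\label{space sec}

\begin{proof}[Proof of Corollary \ref{main cor}]
Let $\kappa(g')$ be the largest sectional curvature of a metric $g'$,
and let $h$ be a negative variation of $g$. If $\kappa(g)<0$, then $g$
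is an interior point of $\mathcal R^{\le0}$. So assume that
$\kappa(g)=0$. For $g'$ near $g$, the largest curvature is attained
only near the planes $n^\perp$, $n\in N$. By \eqref{variation} and
continuity, there is $\epsilon>0$ such that
\begin{equation}\label{monotone}
t\mapsto\kappa(g'+th')\quad\text{is strictly decreasing on }
[-\epsilon,\epsilon]
\end{equation}
for all $(g',h')$ near $(g,h)$.

Write the metrics near $g$ as $g+l+th$, where $l$ lies in a closed
hyperplane complementary to $h$. By \eqref{monotone}, for small $l$,
the function $\kappa(g+l+th)$ has a unique zero
$t(l)\in(-\epsilon,\epsilon)$, and this zero depends continuously on
$l$. Near $g$, the space $\mathcal R^{\le0}$ is given by $t\ge t(l)$.
The map $(l,t)\mapsto(l,\,t-t(l))$ identifies it locally with a closed
half-space. So it is locally contractible at $g$.

Negative variations of a metric form a convex set, and each of them
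remains a negative variation for nearby nonpositively curved metrics.
By Theorem \ref{point thm}, a partition of unity on the metrizable
space $\mathcal R^{\mathrm{qn}}$ gives a negative variation $h(g)$ that
depends continuously on $g$. By \eqref{monotone} and a second partition
of unity, we may rescale it such that $g+th(g)\in\mathcal R^{<0}$ for
$0<t\le1$. This homotopy shows that $g\mapsto g+h(g)$ is a homotopy
inverse of the inclusion.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aubin}
T. Aubin, \emph{M\'etriques riemanniennes et courbure},
J. Differential Geom. \textbf{4} (1970), 383--424.

\bibitem{BBE}
W. Ballmann, M. Brin, and P. Eberlein, \emph{Structure of manifolds of
nonpositive curvature. I}, Ann. of Math. (2) \textbf{122} (1985),
171--203.

\bibitem{Bony}
J.-M. Bony, \emph{Principe du maximum, in\'egalit\'e de Harnack et
unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques
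d\'eg\'en\'er\'es}, Ann. Inst. Fourier \textbf{19} (1969), 277--304.

\bibitem{BDS}
J.-P. Bourguignon, A. Deschamps, and P. Sentenac, \emph{Conjecture de
H. Hopf sur les produits de vari\'et\'es}, Ann. Sci. \'Ecole Norm. Sup.
(4) \textbf{5} (1972), 277--302.

\bibitem{BrendleSchoen}
S. Brendle and R. Schoen, \emph{Classification of manifolds with weakly
$1/4$-pinched curvatures}, Acta Math. \textbf{200} (2008), 1--13.

\bibitem{BridsonHaefliger}
M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive
curvature}, Springer, 1999.

\bibitem{Buyalo}
S. Buyalo, \emph{Euclidean planes in three-dimensional manifolds of
nonpositive curvature}, Mat. Zametki \textbf{43} (1988), 103--114.

\bibitem{CaoChen}
J. Cao and X. Chen, \emph{Minimal volume and simplicial norm of
visibility $n$-manifolds and compact $3$-manifolds}, arXiv:0812.3353.

\bibitem{CheegerGromoll}
J. Cheeger and D. Gromoll, \emph{On the structure of complete manifolds
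of nonnegative curvature}, Ann. of Math. (2) \textbf{96} (1972),
413--443.

\bibitem{ChowHamilton}
B. Chow and R. Hamilton, \emph{The cross curvature flow of
$3$-manifolds with negative sectional curvature}, Turkish J. Math.
\textbf{28} (2004), 1--10.

\bibitem{Ehrlich}
P. Ehrlich, \emph{Metric deformations of curvature. I}, Geom. Dedicata
\textbf{5} (1976), 1--23.

\bibitem{FarrellOntaneda}
F. T. Farrell and P. Ontaneda, \emph{The space of nonpositively curved
metrics of a negatively curved manifold}, arXiv:1110.6347.

\bibitem{FloritZiller}
L. Florit and W. Ziller, \emph{Manifolds with conullity at most two as
graph manifolds}, arXiv:1611.06572.

\bibitem{GHRS}
M. Ghomi, J. Hoisington, M. Raffaelli, and J. Stavroulakis, \emph{Total
absolute curvature and rigidity of surfaces in Cartan--Hadamard
manifolds}, arXiv:2604.25024.

\bibitem{GhomiSpruck}
M. Ghomi and J. Spruck, \emph{Rigidity of nonpositively curved
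manifolds with convex boundary}, arXiv:2210.05588.

\bibitem{Hamilton}
R. Hamilton, \emph{Four-manifolds with positive curvature operator},
J. Differential Geom. \textbf{24} (1986), 153--179.

\bibitem{Hempel}
J. Hempel, \emph{$3$-manifolds}, Princeton University Press, 1976.

\bibitem{IkedaWatanabe}
N. Ikeda and S. Watanabe, \emph{Stochastic differential equations and
diffusion processes}, second ed., North-Holland, 1989.

\bibitem{Kleiner}
B. Kleiner, \emph{An isoperimetric comparison theorem}, Invent. Math.
\textbf{108} (1992), 37--47.

\bibitem{Schroeder}
V. Schroeder, \emph{Codimension one tori in manifolds of nonpositive
curvature}, Geom. Dedicata \textbf{33} (1990), 251--263.

\bibitem{Strake}
M. Strake, \emph{Curvature increasing metric variations}, Math. Ann.
\textbf{276} (1987), 633--641.

\bibitem{Sullivan}
D. Sullivan, \emph{Cycles for the dynamical study of foliated manifolds
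and complex manifolds}, Invent. Math. \textbf{36} (1976), 225--255.

\bibitem{Walter}
R. Walter, \emph{On the metric projection onto convex sets in
Riemannian spaces}, Arch. Math. \textbf{25} (1974), 91--98.

\end{thebibliography}

\end{document}
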